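\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{remark*}{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\sN}{\mathcal N}
\newcommand{\sC}{\mathcal C}
\DeclareMathOperator{\Vol}{Vol}

\begin{document}

\title[The sharp slope in Korevaar's inequality]{Geometric Removal, the Sharp Slope in Korevaar's Inequality, and a Weyl Law for the Conformal Spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that on every closed orientable surface of genus $\gamma$, the $k$-th Laplace eigenvalue times the area is at most $8\pi k+C\sqrt{\gamma k}+C\gamma$, with $C$ universal. The coefficient $8\pi$ is optimal in every conformal class. The proof removes a neighborhood of some curves and compares what remains with the sphere. A variant shows that the conformal spectrum of every closed manifold obeys a Weyl law whose constant depends only on the dimension.
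\end{abstract}

\maketitle

\section{Introduction}

\subsection{Geometric removal and Korevaar's inequality}
Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n\ge2$, with Laplace eigenvalues
\[
0=\lambda_0(g)<\lambda_1(g)\le\lambda_2(g)\le\cdots .
\]
Its \emph{conformal spectrum} \cite{CE03} is the sequence
\[
\Lambda_k(M,[g]):=\sup_{\tilde g\in[g]}\lambda_k(\tilde g)\Vol(M,\tilde g)^{2/n}.
\]
Korevaar \cite{Kor93} proved the P\'olya-type bound
\begin{equation}\label{kor}
\Lambda_k(M,[g])\le C(M,[g])\,k^{2/n}.
\end{equation}
For an orientable surface $\Sigma$ of genus $\gamma$ he obtained $\Lambda_k\le C(\gamma+1)k$, which answered a question of Yau. In the other direction, Colbois and El Soufi \cite{CE03} showed that on every surface
\begin{equation}\label{lower}
\Lambda_k(\Sigma,[g])\ge8\pi k .
\end{equation}

The analogue of P\'olya's problem in this setting is to find the sharp coefficient of $k$ in \eqref{kor}. The following results are known.
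\begin{itemize}
\item On the sphere $\Lambda_k=8\pi k$, by Karpukhin, Nadirashvili, Penskoi and Polterovich \cite{KNPP21}. On $\R P^2$, $\Lambda_k=4\pi(2k+1)$, by Karpukhin \cite{Kar21}.
\item In genus $\gamma$, $\Lambda_k\le8\pi k\lfloor\frac{\gamma+3}2\rfloor$ \cite{KNPP22}. This extends the bound of Yang and Yau \cite{YY80}.
\item Hassannezhad \cite{Has11} proved $\Lambda_k\le A\gamma+Bk$ with universal, non-sharp constants.
\item For tori, Kao, Lai and Osting \cite{KLO17} conjectured that the supremum of $\Lambda_k$ over all conformal classes is $8\pi^2/\sqrt3+8\pi(k-1)$. The case $k=1$ is Nadirashvili's theorem \cite{Nad96}.
\end{itemize}
To our knowledge, the limit of $\Lambda_k/k$ had not been determined on any other closed surface than $S^2$ and $\R P^2$. We determine it on all of them.

The theme of geometric removal comes from the work of He, Jiang, Lin and Wang \cite{HJLW26} on the Neumann P\'olya conjecture. They start from a domain where a P\'olya inequality is known, remove a set, and balance the loss in the counting function against a lower-order term. They also select a good translate of a lattice by averaging. Our argument has loose analogues of both steps. However, the inequality on the sphere has no margin to spend, and the sets we remove are not small holes. We therefore need an exact expression for the cost of a removal.

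Let $\Sigma$ be a closed surface with a conformal structure. Call a measure $\nu\ge0$ on $\Sigma$ \emph{admissible} if it has a bounded density. The Dirichlet integral is conformally invariant, and we let $\sN(\Sigma,\nu)$ be the largest dimension of a subspace of $H^1(\Sigma)$ on which
\[
q_\nu(u):=\int_\Sigma|\nabla u|^2-\int_\Sigma u^2\,d\nu
\]
is negative definite. By the min-max principle,
\begin{equation}\label{count}
\sN\bigl(\Sigma,\lambda_k(g)\,dA_g\bigr)\le k .
\end{equation}

\begin{definition}
A \emph{removal function} is a Lipschitz function $h:\Sigma\to[0,1]$ such that each component of $\{h>0\}$ is conformally equivalent to an open subset of $S^2$. Its \emph{cost} is
\[
\sC_\nu(h):=\int_\Sigma(1-h^2)\,d\nu+\int_\Sigma|\nabla h|^2 .
\]
\end{definition}

\begin{theorem}\label{removal}
For every admissible measure $\nu$ and every removal function $h$,
\[
8\pi\,\sN(\Sigma,\nu)\ge\nu(\Sigma)-\sC_\nu(h).
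\]
\end{theorem}

The proof uses an obstacle problem to convert the removal into a new nonnegative potential on the sphere. A related reduction, from signed to nonnegative potentials, was made by Grigor'yan, Nadirashvili and Sire \cite{GNS16}.

\subsection{Surfaces, with explicit constants}
Our main result follows by constructing removal functions of small cost.

\begin{theorem}\label{main}
Let $\Sigma$ be a closed orientable surface of genus $\gamma\ge2$. For every metric $g$ and every $k\ge1$,
\[
\lambda_k(g)\operatorname{Area}(\Sigma,g)\le8\pi\Bigl(\sqrt k+131\sqrt{\gamma-1}\Bigr)^2 .
\]
\end{theorem}

\begin{theorem}\label{torus}
Let $g$ be a metric on the torus. Let $s$ be the length of the shortest closed geodesic of the unit-area flat metric in $[g]$, so that $s^2\le2/\sqrt3$. For every $k\ge1$,
\[
\lambda_k(g)\operatorname{Area}(T^2,g)\le\Bigl(\frac{\pi s}2+\sqrt{8\pi k+\frac{\pi^2s^2}4}\Bigr)^2 .
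\]
\end{theorem}

This is smaller than the previous bound $16\pi k$ for every $k$. For $k=1,2,3$ the right side is at most $48.7$, $80.6$, $111.0$. The values predicted in \cite{KLO17} are approximately $45.6$, $70.7$, $95.9$.

Combining the two theorems with \eqref{lower} and \cite{KNPP21} gives the sharp slope.

\begin{corollary}\label{cor}
There is a universal $C$ such that every conformal class on a closed orientable surface of genus $\gamma$ satisfies
\[
8\pi k\le\Lambda_k(\Sigma,[g])\le8\pi k+C\sqrt{\gamma k}+C\gamma,\qquad k\ge1.
\]
In particular, Hassannezhad's inequality holds with every $B>8\pi$, for a suitable $A=A(B)$, and with no $B<8\pi$.
\end{corollary}

\begin{remark*}
A term of order $\gamma$ is necessary, since the largest normalized $\lambda_1$ grows linearly with the genus \cite{BM01}. We do not claim that $\sqrt{\gamma k}$ is optimal. The conjecture of \cite{KLO17} predicts a bounded remainder on the torus, and we prove that conjecture only to leading order.
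\end{remark*}

\begin{remark*}
By \cite{GKL21}, $\Lambda_k(\Sigma,[g])$ is also the supremum of the perimeter-normalized $k$-th Steklov eigenvalue over smooth subdomains of $\Sigma$. The corollary therefore gives the sharp slope for Steklov eigenvalues, uniformly in the number of boundary components.
\end{remark*}

\subsection{More manifolds}
A \emph{weight} is a measurable function $\rho$ bounded between two positive constants. The metric $\rho^2g$ has Rayleigh quotient
\[
\int|\nabla u|^2\rho^{n-2}\,dv_g\Big/\int u^2\rho^n\,dv_g .
\]
For a weight on the Euclidean unit cube $Q\subset\R^n$, let $\sN_Q(\rho)$ count the Neumann eigenvalues below $1$. Set
\begin{equation}\label{bn}
b_n:=\inf_\rho\frac{\sN_Q(\rho)}{\int_Q\rho^n\,dx}.
\end{equation}
Thus $b_n$ is the best constant in the Neumann P\'olya inequality for conformal metrics on a cube. By scaling, it does not depend on the size of the cube.

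\begin{theorem}\label{weyl}
We have $b_n>0$, and for every closed connected manifold $(M,g)$ of dimension $n\ge2$, orientable or not,
\[
\lim_{k\to\infty}\frac{\Lambda_k(M,[g])}{k^{2/n}}=b_n^{-2/n}.
\]
For $n=2$ the limit is $8\pi$.
\end{theorem}

We do not determine $b_n$ for $n\ge3$. The idea of identifying a limit with a best constant by packing copies appears in \cite{CE14} for Euclidean domains. It also appears in the Weyl law for the volume spectrum \cite{LMN18}.

\subsection*{Plan of the paper}
Section~\ref{pre} contains two lemmas. Theorem~\ref{removal} is proved in Section~\ref{secrem}, Theorems~\ref{main} and~\ref{torus} in Section~\ref{secsurf}, and Theorem~\ref{weyl} in Section~\ref{secweyl}.

\section{Inequalities on the sphere and on cylinders}\label{pre}

\subsection{The sphere}
We use the theorem of \cite{KNPP21}: every smooth metric on $S^2$ satisfies $\lambda_k\cdot\operatorname{Area}\le8\pi k$ for all $k\ge1$.

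\begin{lemma}\label{sphere}
Every admissible measure $\nu$ on $S^2$ satisfies $\nu(S^2)\le8\pi\,\sN(S^2,\nu)$.
\end{lemma}

\begin{proof}
Write $\nu=V\,dA$ with respect to the round metric. We may assume $\nu\ne0$. Then $k:=\sN(S^2,\nu)\ge1$, because $q_\nu(1)<0$. If $V$ is smooth and positive, then $\nu$ is the area measure of a conformal metric with $\lambda_k\ge1$, and the quoted theorem applies.

In general, let $Z\subset H^1(S^2)$ be the $L^2$-orthogonal complement of the $k$ eigenfunctions of $-\Delta-V$ with negative eigenvalue. Then $q_\nu\ge0$ on $Z$. Since $\nu\ne0$, the Sobolev and Poincar\'e inequalities give
\[
\|u\|_{L^4}^2\le C\Bigl(\int|\nabla u|^2+\int u^2\,d\nu\Bigr)\le2C\int|\nabla u|^2,\qquad u\in Z .
\]
Choose smooth positive $V_j\to V$ in $L^2$, and put $\epsilon_j=2C\|V_j-V\|_{L^2}$. On $Z$ we have $\int V_ju^2\le(1+\epsilon_j)\int|\nabla u|^2$. Hence $\sN(S^2,(1+\epsilon_j)^{-1}V_j\,dA)\le k$. Apply the smooth case and let $j\to\infty$.
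\end{proof}

\subsection{Cutting a cylinder}

\begin{lemma}\label{cyl}
Let $A\subset\Sigma$ be a smoothly and conformally embedded copy of $(\R/2\pi\Z)\times[0,L]$, and let $\nu(A)=8\pi X$. There is a Lipschitz function $h:\Sigma\to[0,1]$, equal to $1$ outside $A$, whose zero set is a circle $(\R/2\pi\Z)\times\{y_0\}$ with $0<y_0<L$, and such that
\[
\int(1-h^2)\,d\nu+\int|\nabla h|^2\le8\pi\Bigl(2\sqrt{X/L}+1/L\Bigr).
\]
\end{lemma}

\begin{proof}
Divide $A$ into $m=\lfloor\sqrt{XL}\rfloor+1$ cylinders of length $L/m$. One of them has measure at most $8\pi X/m$. Let $y_0$ be its middle height. Put $h=2m|y-y_0|/L$ on that cylinder and $h=1$ elsewhere. Then $\int|\nabla h|^2=8\pi m/L$, so the left side is at most $8\pi(X/m+m/L)$. Finally, $\sqrt{XL}<m\le\sqrt{XL}+1$.
\end{proof}

\section{Proof of Theorem \ref{removal}}\label{secrem}

Put $J(f):=\int f^2\,d\nu-\int|\nabla f|^2$, so that $J(h)=\nu(\Sigma)-\sC_\nu(h)$. The main step is a Dirichlet version of Lemma~\ref{sphere}.

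\begin{lemma}\label{obst}
Let $D\subset S^2$ be open and let $\nu$ be a nonnegative measure with bounded density on $D$. Let $N$ be the largest dimension of a subspace of $H^1_0(D)$ on which $q_\nu$ is negative definite. Then
\[
8\pi N\ge J(f)\qquad\text{for all } f\in K:=\{f\in H^1_0(D):0\le f\le1\}.
\]
\end{lemma}

\begin{proof}
Extend $\nu$ and all elements of $K$ by zero. A maximizing sequence for $J$ on $K$ is bounded in $H^1$. By weak compactness and Rellich's theorem, $J$ has a maximizer $f\in K$. It suffices to treat this $f$. Define
\[
\ell(\varphi):=\int f^2\varphi\,d\nu-\int\nabla f\cdot\nabla(\varphi f),\qquad\varphi\in C^\infty(S^2).
\]
We claim that
\begin{equation}\label{LS}
0\le\ell(\varphi)\le\int\varphi\,d\nu\qquad\text{whenever }\varphi\ge0 .
\end{equation}
This is an inequality of Lewy--Stampacchia type \cite{LS70}, and we prove it directly.

For small $t>0$ we have $(1-t\varphi)f\in K$, and
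\[
0\ge J\bigl((1-t\varphi)f\bigr)-J(f)=-2t\,\ell(\varphi)+O(t^2).
\]
This gives the lower bound in \eqref{LS}.

Next, $f_t:=\min\{(1+t\varphi)f,1\}$ lies in $K$ and satisfies $f_t\ge f$. Since $\nu\ge0$ and $J(f_t)\le J(f)$,
\[
\int|\nabla f|^2\le\int|\nabla f_t|^2\le\int\bigl|\nabla\bigl((1+t\varphi)f\bigr)\bigr|^2 .
\]
Comparing the terms of first order in $t$ gives $\int\nabla f\cdot\nabla(\varphi f)\ge0$. As $f\le1$, the upper bound in \eqref{LS} follows.

By \eqref{LS}, $\ell$ is integration against a measure $\nu'$ with $0\le\nu'\le\nu$. So $\nu'$ is admissible on $S^2$, and its mass is
\[
\nu'(S^2)=\ell(1)=J(f).
\]
For $v\in C^\infty(S^2)$ we have $fv\in H^1_0(D)$ and $|\nabla(fv)|^2=f^2|\nabla v|^2+\nabla f\cdot\nabla(v^2f)$. Therefore
\begin{equation}\label{transplant}
q_\nu(fv)=\int f^2|\nabla v|^2-\ell(v^2)\le q_{\nu'}(v).
\end{equation}
By Lemma~\ref{sphere} and the density of smooth functions, $q_{\nu'}$ is negative definite on a space $E\subset C^\infty(S^2)$ with $8\pi\dim E\ge J(f)$. By \eqref{transplant}, the map $v\mapsto fv$ is injective on $E$, and $q_\nu$ is negative definite on its image.
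\end{proof}

\begin{proof}[Proof of Theorem \ref{removal}]
Fix $\delta>0$ and put $h_\delta=(h-\delta)_+$. The compact set $\{h\ge\delta\}$ meets only finitely many components $U_1,\dots,U_p$ of $\{h>0\}$. Each $D_i:=U_i\cap\{h>\delta/2\}$ is relatively compact in $U_i$. Hence, after embedding $U_i$ conformally in $S^2$, the measure $\nu$ has bounded density on $D_i$.

Apply Lemma~\ref{obst} to $h_\delta|_{D_i}$ for each $i$. The resulting subspaces have disjoint supports in $\Sigma$, so $q_\nu$ is negative definite on their direct sum. Thus $8\pi\,\sN(\Sigma,\nu)\ge J(h_\delta)$. Letting $\delta\to0$ completes the proof.
\end{proof}

\section{Proof of Theorem \ref{main} and calculations for tori}\label{secsurf}

Throughout this section $\nu=\lambda_k(g)\,dA_g$. By \eqref{count} and Theorem~\ref{removal}, every removal function satisfies
\begin{equation}\label{basic}
\nu(\Sigma)\le8\pi k+\sC_\nu(h).
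\end{equation}

\subsection{Proof of Theorem \ref{main}}
As in \cite{Has11}, we work with the hyperbolic metric in $[g]$. It has area $4\pi(\gamma-1)$, and all distances below refer to it. We use the collar theorem \cite[Theorems 4.1.1 and 4.1.6]{Bus92} in the following form: the points with injectivity radius at most $\operatorname{arcsinh}1=0.88\ldots$ lie in a finite union of pairwise disjoint embedded cylinders.

Let $T$ be the set where the injectivity radius is at least $0.85$. Choose a maximal family $x_1,\dots,x_p\in T$ with mutual distances at least $0.4$. The open discs $B(x_i,0.4)$ cover $T$. The discs $B(x_i,0.2)$ are embedded and disjoint, and each has area $4\pi\sinh^2(0.1)>0.04\pi$. Hence
\[
p\le100(\gamma-1).
\]

Let $A_i=\{x:0.4\le d(x,x_i)\le0.8\}$. The coordinate $\log\tanh(d/2)$ identifies $A_i$ conformally with a cylinder as in Lemma~\ref{cyl}, of length
\[
L=\log\frac{\tanh0.4}{\tanh0.2}>0.65 .
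\]
If $x\in A_i$, then $B(x_i,0.2)\subset B(x,1)$. The latter has area at most $4\pi\sinh^2(0.5)<4\pi\cdot0.272$. So every point lies in at most $27$ of the $A_i$. Writing $\nu(\Sigma)=8\pi X$ and $\nu(A_i)=8\pi X_i$, we obtain
\[
\sum_iX_i\le27X .
\]

Lemma~\ref{cyl} gives functions $h_i$, each vanishing exactly on a circle $\partial B(x_i,r_i)$ with $0.4<r_i<0.8$. Put $h=\min_ih_i$.

We check that $h$ is a removal function. A component $U$ of $\{h>0\}$ meets none of these circles. Either $U$ lies inside one of the embedded discs $B(x_i,r_i)$, or it is disjoint from all of them. In the second case $U$ is disjoint from $T$, so it lies in one of the cylinders from the collar theorem. In both cases $U$ embeds conformally in $S^2$.

Almost everywhere, $1-h^2\le\sum_i(1-h_i^2)$ and $|\nabla h|^2\le\sum_i|\nabla h_i|^2$. By the Cauchy--Schwarz inequality and the bound $p/L\le154(\gamma-1)$,
\[
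\frac{\sC_\nu(h)}{8\pi}\le2\sqrt{\frac{27pX}L}+\frac pL\le129\sqrt{(\gamma-1)X}+154(\gamma-1).
\]
Substituting this in \eqref{basic} and completing the square gives
\[
\Bigl(\sqrt X-64.5\sqrt{\gamma-1}\Bigr)^2\le k+4315(\gamma-1).
\]
Since $64.5+\sqrt{4315}<131$, we conclude that $\sqrt X\le\sqrt k+131\sqrt{\gamma-1}$. \qed

\subsection{Proof of Theorem \ref{torus}}
Write the flat torus as $\R^2/\Gamma$, where $\Gamma$ has covolume one and shortest vector $(s,0)$. The second coordinate $y$ descends to a map onto the circle $\R/s^{-1}\Z$. Its fibers are closed geodesics of length $s$.

Put $m=\nu(T^2)$. We claim that
\begin{equation}\label{tor}
m\le8\pi k+\pi s\sqrt m .
\end{equation}
This is clear if $m\le\pi^2s^2$. Otherwise $w:=\pi/(2\sqrt m)$ is less than $1/(2s)$. For $t\in\R/s^{-1}\Z$ define
\[
h_t=\sin\Bigl(\frac\pi2\min\Bigl\{\frac{\operatorname{dist}(y,t)}w,1\Bigr\}\Bigr).
\]
The set $\{h_t>0\}$ is a cylinder, so $h_t$ is a removal function. Its Dirichlet integral is $\pi^2s/(4w)$.

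At each point of the torus, the mean of $1-h_t^2$ over $t$ equals $sw$. By Fubini's theorem, some $t$ satisfies
\[
\sC_\nu(h_t)\le swm+\frac{\pi^2s}{4w}=\pi s\sqrt m .
\]
Now \eqref{basic} gives \eqref{tor}. Solving \eqref{tor} for $\sqrt m$ proves the theorem. \qed

\section{Proof of Theorem \ref{weyl}}\label{secweyl}

Fix $0<\epsilon<1/2$ and put $\kappa=(1+\epsilon)^{n+1}$. Call a chart \emph{good} if $(1+\epsilon)^{-1}g_{\rm Eucl}\le g\le(1+\epsilon)g_{\rm Eucl}$ on it. Good charts cover $M$. In a good chart, replacing $g$ by $g_{\rm Eucl}$ changes weighted volumes and Rayleigh quotients by a factor at most $\kappa$.

\subsection{The lower bound}
Fix a weight $\rho_0$ on the unit cube, and put $N_0=\sN_Q(\rho_0)\ge1$ and $V_0=\int_Q\rho_0^n$. Given $k>N_0$, let $m=\lfloor(k-1)/N_0\rfloor$. Place $m$ disjoint closed cubes in a good chart. On a cube $a+rQ$ use the weight $r^{-1}\rho_0((x-a)/r)$.

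The complement of the cubes is a connected Lipschitz domain. Give it a constant weight so small that its first nonzero Neumann eigenvalue exceeds $1$. Call the resulting weight $\rho$. By Neumann bracketing, $\rho^2g$ has at most $mN_0+1\le k$ eigenvalues below $1/\kappa$. Thus
\[
\lambda_k(\rho^2g)\ge1/\kappa,\qquad\Vol(\rho^2g)\ge mV_0/\kappa .
\]

Choose smooth weights $\rho_j\to\rho$ almost everywhere, with uniform positive upper and lower bounds. Their first $k+1$ normalized eigenfunctions are bounded in $H^1$. Along any subsequence, a further subsequence converges weakly in $H^1$ and strongly in $L^2$. The limits are orthonormal for $\rho^n\,dv_g$, and the energy is lower semicontinuous. Hence $\liminf_j\lambda_k(\rho_j^2g)\ge\lambda_k(\rho^2g)$.

It follows that $\Lambda_k^{n/2}\ge\kappa^{-1-n/2}mV_0$. Let $k\to\infty$, then let $\epsilon\to0$, and optimize over $\rho_0$. We obtain
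\begin{equation}\label{liminf}
\liminf_{k\to\infty}\Lambda_k^{n/2}/k\ge1/b_n .
\end{equation}
Together with \eqref{kor}, this shows that $b_n>0$.

\subsection{Removal near the boundary of a cube}

\begin{lemma}\label{soft}
Let $Q\subset\R^n$ be a cube, and let $\chi:Q\to[0,1]$ be Lipschitz and zero on $\partial Q$. There is a constant $C_0=C_0(Q,\chi,\epsilon)$ with the following property. For every weight $\rho$, there is a subspace of $H^1_0(Q)$ of dimension at least
\[
b_n\int_Q(\chi\rho)^n\,dx-C_0
\]
on which the Euclidean Rayleigh quotient with weight $\rho$ is less than $(1+2\epsilon)/(1-\epsilon)$.
\end{lemma}

\begin{proof}
Choose $c>0$ with $(1+\epsilon^{-1})\frac{n^2}4\|\nabla\chi\|_\infty^2\le\epsilon c^2$. Put $\tilde\rho=\max\{\chi\rho,c\}$ and
\[
\mathcal E(u)=\int_Q\tilde\rho^{\,n-2}|\nabla u|^2,\qquad\mathcal M(u)=\int_Q\tilde\rho^{\,n}u^2 .
\]
By \eqref{bn}, there is a subspace of $H^1(Q)$ of dimension at least $b_n\int(\chi\rho)^n$ whose nonzero elements satisfy $\mathcal E(u)<\mathcal M(u)$.

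Within it, impose orthogonality to the unweighted Neumann eigenfunctions of $Q$ with eigenvalue below $c^2/\epsilon$. The number $C_0$ of these conditions does not depend on $\rho$. Every remaining $u\ne0$ satisfies
\[
c^n\int u^2\le\epsilon c^{n-2}\int|\nabla u|^2\le\epsilon\,\mathcal E(u)\le\epsilon\,\mathcal M(u).
\]

Let $v=\chi^{n/2}u\in H^1_0(Q)$. Since $\tilde\rho^{\,n}\le(\chi\rho)^n+c^n$,
\[
\int\rho^nv^2\ge(1-\epsilon)\mathcal M(u).
\]
In particular, the map $u\mapsto v$ is injective. Using $\chi\le1$, $\chi\rho\le\tilde\rho$ and $\tilde\rho\ge c$, we also have
\begin{align*}
\int\rho^{n-2}|\nabla v|^2
&\le(1+\epsilon)\mathcal E(u)+(1+\epsilon^{-1})\frac{n^2}4\|\nabla\chi\|_\infty^2\int\tilde\rho^{\,n-2}u^2\\
&<(1+2\epsilon)\mathcal M(u).\qedhere
\end{align*}
\end{proof}

\subsection{The upper bound}
We choose the cubes by averaging, so that they capture most of the volume of any given conformal metric.

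Take good charts $U_1,\dots,U_p$ and Lipschitz functions $\varphi_j:M\to[0,1]$, compactly supported in $U_j$, such that the sets $\{\varphi_j=1\}$ cover $M$. Let $t_1,\dots,t_p$ be independent and uniform in $(0,1)$. The sets
\[
P_j=\{\varphi_j>t_j\}\setminus\bigcup_{i<j}\{\varphi_i>t_i\}
\]
partition $M$. In each $U_j$ take a cubical grid of mesh $\eta$, with an independent uniform translation. Keep those closed cubes of the $j$-th grid that lie in $P_j$. The kept cubes have disjoint interiors. The \emph{core} of a cube is the concentric cube scaled by $1-\epsilon$.

For small $\eta$, every cube of the $j$-th grid that meets $\operatorname{supp}\varphi_j$ lies in $U_j$. On such a cube each $\varphi_i$ oscillates by at most $K\eta$, with $K$ independent of $\eta$. Fix $\eta$ so small that also $2pK\eta\le\epsilon$. The number of kept cubes is then bounded by a constant depending only on $(M,g)$ and $\epsilon$.

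Fix $x\in M$. With probability at least $1-\epsilon$, we have $|\varphi_i(x)-t_i|>K\eta$ for all $i$. In that case, if $x\in P_j$, the cube of the $j$-th grid containing $x$ is kept. Given the $t_i$, the point $x$ lies in the core of that cube with probability $(1-\epsilon)^n$. By Fubini's theorem, for each smooth $\rho>0$ there is an outcome in which the cores of the kept cubes carry at least $(1-\epsilon)^{n+1}\Vol(\rho^2g)$ of the volume.

Apply Lemma~\ref{soft} to every kept cube, using translates of one function $\chi$ that equals $1$ on the core. Taking the direct sum gives a subspace of $H^1(M)$ of dimension at least
\[
b_n\kappa^{-1}(1-\epsilon)^{n+1}\Vol(\rho^2g)-C_1 ,
\]
where $C_1$ does not depend on $\rho$. On this subspace the Rayleigh quotient of $\rho^2g$ is less than $\tau:=\kappa(1+2\epsilon)/(1-\epsilon)$.

Normalize $\rho$ by a constant factor so that $\lambda_k(\rho^2g)=\tau$. The dimension above is then at most $k$. Therefore
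\[
\Lambda_k^{n/2}\le\frac{\tau^{n/2}\kappa}{(1-\epsilon)^{n+1}}\cdot\frac{k+C_1}{b_n}.
\]
Let $k\to\infty$ and then $\epsilon\to0$. With \eqref{liminf}, this proves that $\Lambda_k^{n/2}/k\to1/b_n$. Taking $M=S^2$ and using \cite{KNPP21} gives $b_2=1/(8\pi)$. \qed

\end{document}
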